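\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\usepackage[bookmarks=false]{hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}

\begin{document}

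\title{Von Neumann algebras of hyperbolic lattices remember the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isomorphism problem for the II$_1$ factors of lattices in the isometry groups of real and complex hyperbolic spaces. Our tool is a rapid decay inequality for conjugation representations, which we show is stable under deformations that are small only in the $2$-norm. Passing to an ultrapower, we transfer first cohomology, together with the decay rate of its coefficients, across an isomorphism of group factors. We deduce that if lattices in $\SO_0(n,1)$ and $\SO_0(m,1)$, with $n\geq4$, have stably isomorphic von Neumann algebras, then $n=m$. The same holds for lattices in $\PU(n,1)$. In particular, the von Neumann algebra of the fundamental group of an orientable hyperbolic manifold of finite volume determines the dimension of the manifold.
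\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and motivation}

A basic problem about group von Neumann algebras is to decide how much of a simple Lie group can be recovered from the factor $L(\Gamma)$ of a lattice $\Gamma$; see \cite{dlH95} for early questions of this kind. In rank one, the landmark result is due to Cowling and Haagerup \cite{CH}: for lattices in $\mathrm{Sp}(n,1)$, the factor remembers $n$. Their invariant, the weak amenability constant, equals $1$ for every lattice in $\SO(n,1)$ or $\mathrm{SU}(n,1)$, and so it leaves these two families untouched.

The factors in these two families are hard to tell apart. They all have the Haagerup property, and they are all strongly solid \cite{Sin}. Free entropy separates free groups and surface groups from the other lattices \cite{Voi,BDJ,Jung,Shl}. Beyond this, we know of no earlier result distinguishing a lattice in $\SO(n,1)$ from a lattice in $\SO(m,1)$ when $m>n\geq3$. In measured group theory many such pairs are separated by $\ell^2$-Betti numbers \cite{Gab}, and one could hope for a von Neumann algebraic version of these numbers \cite{CS}. The recently announced isomorphism $L(\mathbb F_2)\cong L(\mathbb F_3)$ \cite{OAI} shows that they are not invariants of the factor. It also makes it natural to ask whether the factors of hyperbolic lattices collapse to a few isomorphism classes.

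We approach this question through the rapid decay property of Haagerup and Jolissaint \cite{Haa,Jol}. Building on \cite{AGKP}, Hayes, Kunnawalkam Elayavalli and Robert \cite{HKR} turned rapid decay into a general method for controlling ultrapowers. One starts with a family of maps that is understood only in $L^2$. One then shows that a rapid decay inequality survives along the family, in a slightly inflated form, and uses the powers $(a^*a)^r$ to remove unwanted constants. The outcome is an operator norm bound in the ultrapower. In \cite{HKR} the goal is selflessness; see \cite{AJW} for a related use of rapid decay together with spectral gap. Here we prove estimates of a similar kind for deformations of II$_1$ factors, in the sense of Popa's deformation/rigidity theory \cite{Pop}.

\subsection{Main results}

We write $M^r$ for the amplification of a II$_1$ factor $M$ by $r>0$, and we call $M$ and $M^r$ stably isomorphic. Our first theorem shows that no collapse occurs.

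\begin{introthm}\label{thmA}
Let $n,m\geq2$, and let $\Gamma$ and $\Lambda$ be lattices in groups $G$ and $G'$. Suppose that $L(\Gamma)$ and $L(\Lambda)$ are stably isomorphic.
\begin{enumerate}[(i)]
\item If $G=\SO_0(n,1)$ and $G'=\SO_0(m,1)$, with $\max(n,m)\geq4$, then $n=m$.
\item If $G=\PU(n,1)$ and $G'=\PU(m,1)$, then $n=m$.
\item If $G=\SO_0(n,1)$ and $G'=\PU(m,1)$, then $n=2m+1$.
\end{enumerate}
\end{introthm}

The lattices need not be cocompact or torsion-free. The pair $\{n,m\}=\{2,3\}$, omitted in (i), is the one handled by free entropy. Consequently, the von Neumann algebra of the fundamental group determines the dimension of an orientable hyperbolic manifold of finite volume (Corollary \ref{cor:manifolds}). We also obtain infinitely many hyperbolic groups with the Haagerup property whose factors are pairwise not stably isomorphic.

Theorem \ref{thmA} is a special case of a statement about critical exponents. Let $X$ be a real or complex hyperbolic space, let $G_X$ be the identity component of its isometry group, and set
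\[
Q(\bH^n_\bR)=n-1,\qquad Q(\bH^n_\bC)=2n.
\]
We write $\delta(\Lambda)$ for the critical exponent of a discrete subgroup $\Lambda<G_X$. It equals $Q(X)$ when $\Lambda$ is a lattice.

\begin{introthm}\label{thmB}
Let $X$ and $X'$ be real or complex hyperbolic spaces with $Q(X)\geq3$. Let $\Gamma<G_X$ be a lattice and $\Lambda<G_{X'}$ a discrete icc subgroup. If $L(\Gamma)$ and $L(\Lambda)$ are stably isomorphic, then $\delta(\Lambda)\geq Q(X)$.
\end{introthm}

Under the stronger assumption $\Lambda\cong\Gamma$, this inequality is known; see Shalom \cite{Sha1}. His invariant is the least $p$ for which a representation with $\ell^p$ coefficients carries first cohomology. The point of this paper is that the von Neumann algebra detects this exponent. This is not special to lattices, as the next theorem shows. The terminology is recalled in Sections \ref{sec:prelim} and \ref{sec:RD}.

\begin{introthm}\label{thmC}
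Let $\Gamma$ be a finitely generated nonamenable group with the rapid decay property, in which every nontrivial element has amenable centralizer. Let $2\leq p<\infty$, and let $\Lambda$ be a countable icc group with an unbounded cocycle into an orthogonal $\ell^p$-representation. If $L(\Gamma)$ and $L(\Lambda)$ are stably isomorphic, then $\Gamma$ has a nonzero harmonic cocycle into a unitary representation $\rho$ such that, for some $\alpha>0$,
\[
\Big(\sum_{|g|\leq R}|\ip{\rho(g)\xi,\eta}|^p\Big)^{1/p}\lesssim(1+R)^\alpha\|\xi\|\,\|\eta\|
\]
for all vectors $\xi,\eta$ and all $R\geq0$.
\end{introthm}

The assumptions on $\Gamma$ hold for every torsion-free nonelementary hyperbolic group \cite{Jol,dlH88}.

\subsection{Roadmap of the proofs}

Suppose that $M=L(\Gamma)=L(\Lambda)$. A cocycle of $\Lambda$ gives an algebra $\cM\supseteq M$ and automorphisms $\theta_n$ of $\cM$ that tend to the identity. If the cocycle takes values in an $\ell^p$-representation, then the coefficients of the bimodule $L^2(\cM)\ominus L^2(M)$ lie in the Schatten class $\mathcal S_p$. This condition does not refer to $\Lambda$. We call such data a \emph{deformation of class $p$}; they are constructed in Section \ref{sec:deform}. Gaussian deformations are due to Peterson and Sinclair \cite{PS,Sin}, and Schatten class conditions on bimodules have been used before, for example in \cite{CIW}.

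\subsection*{The rapid decay side}
The unitaries $(u_g)_{g\in\Gamma}$ are orthonormal, and the diagonal of an operator in $\mathcal S_p$ is $p$-summable. Hence the conjugation action of $\Gamma$ on $L^2(\cM)\ominus L^2(M)$ has a dense set of $\ell^p$ coefficients, with no control on their norms. Taking powers upgrades this to a uniform inequality (Lemma \ref{lem:power}).

We then need the same inequality for the twisted representations $x\mapsto\theta_n(u_g)xu_g^*$. The difficulty is that $\theta_n(u_g)-u_g$ is small only in the $2$-norm, so these representations need not be close to the conjugation action on vectors of small support. We treat such vectors by passing to their left and right absolute values, on which the twist disappears (Proposition \ref{prop:inflated}). This is the main new step. It plays the role of the inflated rapid decay condition of \cite[Theorem E]{HKR}.

\subsection*{The general technical approach}
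The twisted representations come closer and closer to having invariant vectors, but never have any. Rescaling produces a harmonic cocycle in their ultraproduct, as in work of Mok, Korevaar--Schoen and Shalom \cite{Mok,KS,Sha2}, and the inequality passes to the limit. With the quantity $N_p$ defined in \eqref{eq:Np}, the result is as follows.

\begin{introthm}[Theorem \ref{thm:general}]\label{thmD}
Let $\Gamma$ be a finitely generated group that is not inner amenable. If $L(\Gamma)$ has a deformation of class $p$, then $\Gamma$ has a nonzero harmonic cocycle into a unitary representation $\rho$ with
\[
\|\rho(k)\|\leq\sqrt2\,N_p(k)\qquad\text{for all }k\in\bC[\Gamma].
\]
\end{introthm}

In Section \ref{sec:lattices} we estimate $N_p$ on the balls of $X$, allowing for cusps and torsion. An argument of Pansu \cite{Pan} then shows that a lattice has no such cocycle when $p<Q(X)$.

\section{Preliminaries}\label{sec:prelim}

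\subsection{Preliminary notation}
Inner products are linear in the first variable. We write $A\lesssim B$ if $A\leq cB$ for a constant $c$ that may depend on the groups, spaces and exponents under discussion, but not on the running variables. We write $A\asymp B$ if $A\lesssim B\lesssim A$. Throughout, $2\leq p<\infty$, and $p'$ is the conjugate exponent.

Let $\Gamma$ be a nontrivial countable group, with regular representation $\lambda$. We regard $k\in\bC[\Gamma]$ as a finitely supported function, and put $k^*(g)=\overline{k(g^{-1})}$ and $\pi(k)=\sum_gk(g)\pi(g)$. The conjugation representation on $\ell^2(\Gamma\setminus\{e\})$ is denoted by $\ad$. It is a direct sum of quasi-regular representations $\lambda_{\Gamma/C}$, where $C$ ranges over centralizers of nontrivial elements. If $C$ is amenable, then $\|\lambda_{\Gamma/C}(k)\|\leq\|\lambda(k)\|$. The group $\Gamma$ is \emph{inner amenable} if $\ad$ has almost invariant vectors. A group that is not inner amenable is icc and nonamenable.

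A unitary or orthogonal representation $\pi$ is an \emph{$\ell^p$-representation} if there is a dense subspace $\cV$ such that $\ip{\pi(\cdot)\xi,\eta}\in\ell^p(\Gamma)$ for all $\xi,\eta\in\cV$.

\subsection{Cocycles}
A \emph{cocycle} into $\pi$ is a map $b$ with $b(gh)=b(g)+\pi(g)b(h)$. It is a \emph{coboundary} if $b(g)=\xi-\pi(g)\xi$ for some $\xi$. When $\Gamma$ is finitely generated, we fix a finite symmetric generating set $S$, with word length $|\cdot|$. We call $b$ \emph{harmonic} if $\sum_{s\in S}b(s)=0$. A harmonic coboundary is zero, because
\[
\sum_{s\in S}\|\xi-\pi(s)\xi\|^2=2\operatorname{Re}\Big\langle\sum_{s\in S}(\xi-\pi(s)\xi),\xi\Big\rangle.
\]

\subsection{Hyperbolic spaces and lattices}
Let $X=\bH^n_{\mathbb K}$, where $\mathbb K\in\{\bR,\bC\}$ and $n\geq2$. Points of $X$ are represented by vectors $x\in\mathbb K^{n+1}$ with $[x,x]=1$, where $[x,y]=x_0\bar y_0-\sum_{i\geq1}x_i\bar y_i$. The metric is normalized by $\cosh d(x,y)=|[x,y]|$. With $Q=Q(X)$, balls satisfy $\vol B(z,R)\asymp e^{QR}$ for $R\geq1$. The critical exponent $\delta(\Lambda)$ of a discrete subgroup is the infimum of the $s$ such that $\sum_{h\in\Lambda}e^{-sd(o,ho)}<\infty$, for one or any $o\in X$.

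A lattice $\Gamma<G_X$ is finitely generated and icc, and $\delta(\Gamma)=Q$. Fix a point $o$ with trivial stabilizer, and let $\cD$ be the Dirichlet domain centered at $o$. Since the orbit $\Gamma o$ is uniformly separated,
\begin{equation}\label{eq:count}
\#\{\gamma\in\Gamma:\gamma o\in B(z,R)\}\lesssim e^{QR}\qquad(z\in X,\ R\geq0).
\end{equation}
We need two standard facts about cusps.

\begin{lem}\label{lem:cusps}
Let $\Gamma<G_X$ be a lattice.
\begin{enumerate}[(i)]
\item $\int_\cD e^{\beta d(o,x)}\,dx<\infty$ for every $\beta<Q$.
\item $|\gamma|\lesssim(1+d(o,\gamma o))\,e^{d(o,\gamma o)/2}$ for all $\gamma\in\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{GR}, there is a $\Gamma$-invariant family of open horoballs, forming finitely many orbits, such that $\Gamma$ acts cocompactly on the complement $X_0$ of their union. The family is empty if $\Gamma$ is cocompact. We may assume that the horoballs are at mutual distance at least $1$ and that $o\in X_0$. The cross-section of a cusp at depth $t$ has volume $\asymp e^{-Qt}$, which gives (i).

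Two points of a horosphere at distance $\ell$ in $X$ are joined, within the horosphere, by a path of length $\lesssim e^{\ell/2}$. In the real case the optimal length is $2\sinh(\ell/2)$. In the complex case, let the points differ by the element $(\zeta,s)$ of the Heisenberg group. Then $\cosh\ell\asymp1+|\zeta|^2+|s|$, and there is a path of length $\lesssim1+|\zeta|+|s|^{1/2}$. The geodesic $[o,\gamma o]$ meets at most $1+d(o,\gamma o)$ horoballs. Replacing each excursion by such a path, and applying the \v{S}varc--Milnor lemma to $X_0$, we get (ii).
\end{proof}

\section{Rapid decay for representations}\label{sec:RD}

\subsection{A uniform inequality for $\ell^p$-representations}

For $k\in\bC[\Gamma]$, let $\|k\|_{[p]}$ be the larger of the norms of the left convolutions by $|k|$ and by $|k|^*$ on $\ell^{p'}(\Gamma)$. Set
\begin{equation}\label{eq:Np}
N_p(k)=\max\big(\|\ad(|k|)\|,\ \|k\|_{[p]}\big).
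\end{equation}
Note that $N_p(k)$ depends only on $|k|$. By the Riesz--Thorin theorem,
\begin{equation}\label{eq:RT}
\|k\|_{[p]}\leq\|k\|_1^{1-2/p}\,\|\lambda(|k|)\|^{2/p}.
\end{equation}

Recall that a finitely generated group $\Gamma$ has the \emph{rapid decay property} if there is $\alpha>0$ such that $\|\lambda(k)\|\lesssim(1+R)^\alpha\|k\|_2$ whenever $k$ is supported in $\{|g|\leq R\}$.

\begin{lem}\label{lem:Np}
Let $\Gamma$ be finitely generated.
\begin{enumerate}[(i)]
\item If $\Gamma$ is not inner amenable, there is a finitely supported probability measure $\mu$ with $N_p(\mu)<1/2$.
\item Suppose that $\Gamma$ has the rapid decay property with exponent $\alpha$, and that nontrivial elements have amenable centralizers. Then $N_p(k)\lesssim(1+R)^\alpha\|k\|_{p'}$ whenever $k$ is supported in $\{|g|\leq R\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\mu_0$ be the uniform measure on $S\cup\{e\}$. Neither $\ad$ nor $\lambda$ has almost invariant vectors, so $\|\ad(\mu_0)\|<1$ and $\|\lambda(\mu_0)\|<1$. By \eqref{eq:RT}, a high convolution power of $\mu_0$ will do.

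(ii) We have $\|\ad(|k|)\|\leq\|\lambda(|k|)\|\lesssim(1+R)^\alpha\|k\|_2\leq(1+R)^\alpha\|k\|_{p'}$. For $k$ supported in the ball of radius $R$, we also have $\|k*f\|_1\leq\|k\|_1\|f\|_1$ and $\|k*f\|_2\lesssim(1+R)^\alpha\|k\|_2\|f\|_2$. Bilinear interpolation gives $\|k*f\|_{p'}\lesssim(1+R)^{2\alpha/p}\|k\|_{p'}\|f\|_{p'}$. Apply this to $|k|$ and $|k|^*$.
\end{proof}

The next lemma is the power trick. In this setting it goes back to Cowling, Haagerup and Howe \cite{CHH}; see also \cite{SW}, and compare \cite[Section 3]{HKR}.

\begin{lem}\label{lem:power}
If $\pi$ is a unitary $\ell^p$-representation, then $\|\pi(k)\|\leq\|k\|_{[p]}$ for all $k\in\bC[\Gamma]$.
\end{lem}

\begin{proof}
Let $\xi$ be a unit vector whose coefficient $\varphi=\ip{\pi(\cdot)\xi,\xi}$ lies in $\ell^p$, and put $h=k^**k$. By Jensen's and H\"older's inequalities, for every integer $r\geq1$,
\[
\|\pi(k)\xi\|^{2r}\leq\ip{\pi(h)^r\xi,\xi}\leq\|h^{*r}\|_{p'}\|\varphi\|_p\leq\|k\|_{[p]}^{2r}\|\varphi\|_p.
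\]
Take $2r$-th roots and let $r\to\infty$. Such vectors $\xi$ are dense in the unit sphere.
\end{proof}

\subsection{Stability under small deformations}

We now show that an inequality of this kind survives when one side of the conjugation action is moved slightly in the $2$-norm.

\begin{prop}\label{prop:inflated}
Let $(\cM,\tau)$ be a tracial von Neumann algebra and $g\mapsto u_g$ a homomorphism from $\Gamma$ to its unitary group. Let $\sigma(g)x=u_gxu_g^*$ for $x\in L^2(\cM)$, and assume that
\begin{equation}\label{eq:sigma}
\|\sigma(k)\xi\|_2\leq N_p(k)\|\xi\|_2\qquad\text{for all }k\in\bC[\Gamma]\text{ and }\xi\perp1.
\end{equation}
Let $\theta$ be a trace-preserving automorphism of $\cM$, and put $\rho(g)x=\theta(u_g)xu_g^*$. Let $k\in\bC[\Gamma]$ and $\varepsilon>0$ be such that $\|\theta(u_g)-u_g\|_2\leq\varepsilon^2$ for all $g$ in the support of $k$. Then
\[
\|\rho(k)\xi\|_2\leq\big(\sqrt2\,N_p(k)+3\varepsilon\|k\|_1\big)\|\xi\|_2\qquad\text{for all }\xi\perp1.
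\]
\end{prop}

\begin{proof}
By density we may assume that $\xi\in\cM$, with $\tau(\xi)=0$ and $\|\xi\|_2=1$. Write $\xi=\xi'+\xi''$, where $\xi'=\xi\,1_{[0,1/\varepsilon]}(|\xi|)$. Then
\[
\|\xi'\|\leq1/\varepsilon,\qquad|\tau(\xi')|\leq\|\xi''\|_1\leq\varepsilon,\qquad\|\xi'\|_2^2+\|\xi''\|_2^2=1.
\]

For $g$ in the support of $k$ we have $\|\rho(g)\xi'-\sigma(g)\xi'\|_2\leq\varepsilon^2\|\xi'\|\leq\varepsilon$. Applying \eqref{eq:sigma} to $\xi'-\tau(\xi')1$, we get
\begin{equation}\label{eq:bounded}
\|\rho(k)\xi'\|_2\leq N_p(k)\|\xi'\|_2+2\varepsilon\|k\|_1.
\end{equation}

To handle $\xi''$ we use the classical inequality
\begin{equation}\label{eq:CS}
|\ip{a,b}|^2\leq\ip{|a|,|b|}\,\ip{|a^*|,|b^*|}\qquad(a,b\in\cM).
\end{equation}
To verify it, write $a=|a^*|^{1/2}v|a|^{1/2}$ and $b=|b^*|^{1/2}w|b|^{1/2}$, where $v$ and $w$ are the polar parts. Then
\[
\tau(b^*a)=\tau\big((w^*|b^*|^{1/2}|a^*|^{1/2}v)(|a|^{1/2}|b|^{1/2})\big),
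\]
and \eqref{eq:CS} follows from the Cauchy--Schwarz inequality.

Let $\sigma'(g)=\Ad\theta(u_g)$. The automorphism $\theta$ induces a unitary that fixes $1$ and intertwines $\sigma$ with $\sigma'$, so $\sigma'$ also satisfies \eqref{eq:sigma}. Moreover,
\[
|\rho(g)\xi''|=\sigma(g)|\xi''|,\qquad|(\rho(g)\xi'')^*|=\sigma'(g)|(\xi'')^*|.
\]
Let $\eta\in\cM$ with $\|\eta\|_2=1$. By \eqref{eq:CS} and the Cauchy--Schwarz inequality for the sum over $g$,
\[
|\ip{\rho(k)\xi'',\eta}|\leq\big\langle\sigma(|k|)|\xi''|,|\eta|\big\rangle^{1/2}\,\big\langle\sigma'(|k|)|(\xi'')^*|,|\eta^*|\big\rangle^{1/2}.
\]
Both $|\xi''|$ and $|(\xi'')^*|$ have trace at most $\varepsilon$ and $2$-norm $\|\xi''\|_2$. By \eqref{eq:sigma}, each of the two inner products on the right is at most $N_p(k)\|\xi''\|_2+\varepsilon\|k\|_1$. Hence
\[
\|\rho(k)\xi''\|_2\leq N_p(k)\|\xi''\|_2+\varepsilon\|k\|_1.
\]
Add this to \eqref{eq:bounded} and use $\|\xi'\|_2+\|\xi''\|_2\leq\sqrt2$.
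\end{proof}

\section{Deformations of class $p$}\label{sec:deform}

\begin{defn}\label{def:class}
Let $M$ be a II$_1$ factor. A \emph{deformation of class $p$} of $M$ consists of a tracial von Neumann algebra $(\cM,\tau)$ containing $M$ unitally, and a sequence $(\theta_n)_n$ of trace-preserving automorphisms of $\cM$, with the following properties.
\begin{enumerate}[(D1)]
\item $\|\theta_n(x)-x\|_2\to0$ for all $x\in M$.
\item For every $n$, there is no unitary $w\in\cM$ with $w^*\theta_n(M)w\subseteq M$.
\item There is a dense subspace $\cV\subseteq L^2(\cM)\ominus L^2(M)$ such that, for all $\xi,\eta\in\cV$, some $T\in\mathcal S_p(L^2(M))$ satisfies
\[
\ip{x\xi y^*,\eta}=\ip{Tx,y}\qquad\text{for all }x,y\in M.
\]
\end{enumerate}
\end{defn}

The existence of such a deformation depends only on the isomorphism class of $M$.

\subsection{Deformations from cocycles}

\begin{prop}\label{prop:gauss}
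Let $\Lambda$ be a countable icc group with an unbounded cocycle $c$ into an orthogonal $\ell^p$-representation $(\pi,H)$. Then $L(\Lambda)^r$ has a deformation of class $p$ for every $r>0$.
\end{prop}

\begin{proof}
We use the Gaussian deformation of \cite{PS,Sin}. Let $A$ be the abelian tracial von Neumann algebra generated by unitaries $W(\xi)$, $\xi\in H$, with $W(\xi+\eta)=W(\xi)W(\eta)$ and $\tau(W(\xi))=e^{-\|\xi\|^2}$. The group $\Lambda$ acts on $A$ by $h\cdot W(\xi)=W(\pi(h)\xi)$. Put $P=L(\Lambda)$ and $\widetilde P=A\rtimes\Lambda$, with canonical unitaries $v_h$. The formulas
\[
\alpha_t|_A=\mathrm{id},\qquad\alpha_t(v_h)=W(tc(h))v_h
\]
define trace-preserving automorphisms of $\widetilde P$, which tend to the identity pointwise in the $2$-norm as $t\to0$.

\emph{Step 1: the inclusion $P\subseteq\widetilde P$ satisfies \textup{(D3)}.}
Let $H_0\subseteq H$ be a dense subspace with $\ell^p$ coefficients, and put $f_\xi=W(\xi)-e^{-\|\xi\|^2}1$. For $\xi,\eta\in H_0$, the function
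\[
\varphi(h)=\ip{h\cdot f_\xi,f_\eta}=e^{-\|\xi\|^2-\|\eta\|^2}\big(e^{2\ip{\pi(h)\xi,\eta}}-1\big)
\]
lies in $\ell^p(\Lambda)$. The vectors $f_\xi v_a$, with $\xi\in H_0$ and $a\in\Lambda$, span a dense subspace of $L^2(\widetilde P)\ominus L^2(P)$. For the pair $f_\xi v_a$, $f_\eta v_b$, the operator in (D3) is given by $Tv_h=\varphi(h)v_{b^{-1}ha}$, and it belongs to $\mathcal S_p$. Indeed, the required identity holds on the group algebra, and both sides are separately normal.

In particular, $\Lambda$ acts by conjugation on $L^2(\widetilde P)\ominus L^2(P)$ with coefficients tending to zero, so there are no nonzero invariant vectors in this space. Since $\Lambda$ is icc, $\widetilde P$ is a factor.

\emph{Step 2: a mixing estimate.}
Choose $h_j\in\Lambda$ with $\|c(h_j)\|\to\infty$. We claim that for $t\neq0$,
\begin{equation}\label{eq:mixing}
\|E_P(x\,\alpha_t(v_{h_j})\,y)\|_2\to0\qquad\text{for all }x,y\in\widetilde P.
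\end{equation}
For $x=v_aW(\xi)$ and $y=W(\eta)v_b$, this norm equals $\exp(-\|\xi+tc(h_j)+\pi(h_j)\eta\|^2)$, which tends to zero. The general case follows by linearity and Kaplansky's density theorem.

\emph{Step 3: amplification.}
Write $L(\Lambda)^r=M=qM_l(P)q$ for a projection $q\in M_l(P)$, and put $\cM=qM_l(\widetilde P)q$. Extend $\alpha_t$ entrywise. Property (D3) passes to matrices by tensoring $T$ with an operator on a finite-dimensional space. It then passes to the corner, by using the vectors $q\xi q$ and compressing $T$ to $L^2(M)$.

The projections $\alpha_{1/n}(q)$ and $q$ have the same trace in the finite factor $M_l(\widetilde P)$, and their distance in the $2$-norm tends to zero. Hence there are unitaries $w_n$ with $w_n\alpha_{1/n}(q)w_n^*=q$ and $\|w_n-1\|_2\to0$. The restrictions $\theta_n$ of $\Ad w_n\circ\alpha_{1/n}$ to $\cM$ satisfy (D1).

Suppose that $w^*\theta_n(M)w\subseteq M$ for a unitary $w\in\cM$. Put $\alpha=\alpha_{1/n}$ and $z=w_n^*w$, so that $zz^*=\alpha(q)$ and $z^*\alpha(M)z\subseteq M$. Choose finitely many partial isometries $a_i\in M_l(P)$ with $a_i^*a_i\leq q$ and $\sum_ia_ia_i^*=1$, and put $z_i=\alpha(a_i)z$. Then $\sum_iz_iz_i^*=1$, and $z_i^*\alpha(x)z_{i'}\in M_l(P)$ for all $x\in M_l(P)$. Therefore
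\[
\sum_{i,i'}\|E_{M_l(P)}(z_i^*\alpha(x)z_{i'})\|_2^2=\|x\|_2^2.
\]
For $x=1\otimes v_{h_j}$ this contradicts \eqref{eq:mixing}. Thus (D2) holds.
\end{proof}

\subsection{Discrete groups of hyperbolic isometries}

The following cocycle is classical. The kernel is from \cite{FH}, and for the exponent see \cite{Sha1}. We include the computation.

\begin{prop}\label{prop:cocycle}
Let $\Lambda<G_X$ be an infinite discrete subgroup, and let $p>\delta(\Lambda)$. Then $\Lambda$ has an unbounded cocycle into an orthogonal $\ell^p$-representation.
\end{prop}

\begin{proof}
Put $\psi(x,y)=\log\cosh d(x,y)$. In the ball coordinates $z=(x_1,\dots,x_n)/x_0$ and $w=(y_1,\dots,y_n)/y_0$,
\[
\psi(x,y)=\log|1-\ip{z,w}|-\tfrac12\log(1-|z|^2)-\tfrac12\log(1-|w|^2).
\]
The kernel $-\log|1-\ip{z,w}|=\operatorname{Re}\sum_{j\geq1}\ip{z,w}^j/j$ is positive definite. So there is a map $\kappa$ from $X$ to a real Hilbert space with $\|\kappa(x)-\kappa(y)\|^2=2\psi(x,y)$. Since $\psi$ is invariant, the formula $\pi(h)(\kappa(x)-\kappa(y))=\kappa(hx)-\kappa(hy)$ defines an orthogonal representation on the closed span of these differences. The cocycle $c(h)=\kappa(ho)-\kappa(o)$ is unbounded on $\Lambda$.

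Fix $x,x',y,y'\in X$. Represent $h$ by a matrix preserving $[\cdot,\cdot]$, and put $d=d(o,ho)$. By polarization,
\[
\big\langle\pi(h)(\kappa(x)-\kappa(x')),\kappa(y)-\kappa(y')\big\rangle=\log\left|\frac{[hx,y']\,[hx',y]}{[hx,y]\,[hx',y']}\right|.
\]
The denominator has modulus $\asymp e^{2d}$. Up to sign, its difference with the numerator is the pairing of $hx\wedge hx'$ with $y\wedge y'$. Taking $o=(1,0,\dots,0)$, the singular values of $h$ are $e^d,1,\dots,1,e^{-d}$, so this pairing is $O(e^d)$. The coefficient is therefore $O(e^{-d(o,ho)})$, which is $p$-summable over $\Lambda$.
\end{proof}

\section{Harmonic cocycles from deformations}

\subsection{The general approach}

In this subsection $\Gamma$ is finitely generated and not inner amenable, $M=L(\Gamma)$ has canonical unitaries $u_g$, and $(\cM,(\theta_n)_n)$ is a deformation of class $p$ of $M$. We put $\sigma(g)=\Ad u_g$ on $L^2(\cM)$.

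\begin{lem}\label{lem:sigma}
The representation $\sigma$ satisfies \eqref{eq:sigma}. In particular, if $(x_j)_j$ are almost invariant vectors for $\sigma$, then $\|x_j-\tau(x_j)1\|_2\to0$.
\end{lem}

\begin{proof}
On $L^2(M)\ominus\bC1$ the representation is $\ad$, and $\|\ad(k)\|\leq\|\ad(|k|)\|$. For $\xi,\eta\in\cV$ and $T$ as in (D3), we have $\ip{\sigma(g)\xi,\eta}=\ip{Tu_g,u_g}$. Since $(u_g)_g$ is orthonormal, the $\ell^p$-norm of this function of $g$ is at most $\|T\|_{\mathcal S_p}$. So the restriction of $\sigma$ to $L^2(\cM)\ominus L^2(M)$ is an $\ell^p$-representation, and Lemma \ref{lem:power} applies. The last assertion follows from Lemma \ref{lem:Np}(i).
\end{proof}

We measure how far $\theta_n$ is from being inner on $M$, up to a character. Define
\[
D_n=\inf_{y,\chi}\ \sum_{s\in S}\|\theta_n(u_s)yu_s^*-\chi(s)y\|_2^2,
\]
where $y$ ranges over the unit vectors of $L^2(\cM)$ and $\chi$ over the homomorphisms $\Gamma\to\mathbb T$.

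\begin{lem}\label{lem:Dn}
We have $D_n\to0$, and $D_n>0$ for every $n$.
\end{lem}

\begin{proof}
The first assertion follows from (D1), taking $y=1$ and $\chi=1$.

Suppose that $D_n=0$, and write $\theta=\theta_n$. The group of characters is compact. So there are a character $\chi$ and elements $y_j\in\cM$, with $\|y_j\|_2=1$, such that $\|\theta(u_g)y_ju_g^*-\chi(g)y_j\|_2\to0$ for all $g$. By the Powers--St{\o}rmer inequality, the unit vectors $|y_j|$ are almost invariant for $\sigma$. Lemma \ref{lem:sigma} gives $\|\,|y_j|-1\|_2\to0$. Write $y_j=w_j|y_j|$ with $w_j$ unitary. Then $\|y_j-w_j\|_2\to0$, so the $w_j$ satisfy the same asymptotic relation as the $y_j$.

It follows that $\|\sigma(g)(w_i^*w_j)-w_i^*w_j\|_2\to0$ as $i,j\to\infty$. By Lemma \ref{lem:sigma} again, $\inf_{\zeta\in\mathbb T}\|w_j-\zeta w_i\|_2\to0$. After passing to a subsequence and multiplying by scalars, the $w_j$ converge in the $2$-norm to a unitary $w$. Then $w^*\theta(u_g)w=\chi(g)u_g$ for all $g$, which contradicts (D2).
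\end{proof}

We can now prove Theorem \ref{thmD}, which we restate.

\begin{thm}\label{thm:general}
Let $\Gamma$ be a finitely generated group that is not inner amenable. If $L(\Gamma)$ has a deformation of class $p$, then $\Gamma$ has a nonzero harmonic cocycle into a unitary representation $\rho_0$ with $\|\rho_0(k)\|\leq\sqrt2\,N_p(k)$ for all $k\in\bC[\Gamma]$.
\end{thm}

\begin{proof}
Since $D_n>0$, we can choose $y_n$ and $\chi_n$ for which the sum defining $D_n$ is at most $D_n+D_n^2$. Put
\[
\rho_n(g)x=\overline{\chi_n(g)}\,\theta_n(u_g)xu_g^*\qquad(x\in L^2(\cM)).
\]
Fix a free ultrafilter $\omega$. Let $\cH$ be the Hilbert space ultrapower of $L^2(\cM)$, and let $\rho$ be the ultraproduct of the $\rho_n$.

\emph{Step 1: the limit representation.}
By (D1), the line $\bC1\subseteq\cH$ is invariant under $\rho$. Let $\rho_0$ be the restriction of $\rho$ to $\cH_0=\cH\ominus\bC1$. Every vector of $\cH_0$ is represented by a sequence of vectors orthogonal to $1$. Apply Proposition \ref{prop:inflated} to $\theta_n$ and to the function $k\overline{\chi_n}$, whose absolute value is $|k|$. By (D1) we can take $\varepsilon\to0$ as $n\to\infty$, and so
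\[
\|\rho_0(k)\|\leq\sqrt2\,N_p(k).
\]
By Lemma \ref{lem:Np}(i), $\rho_0$ has no nonzero invariant vectors. The unit vector $y=(y_n)_n$ is invariant under $\rho$, because $D_n\to0$. Hence $\bC y=\bC1$, and $\rho$ is the direct sum of $\rho_0$ and the trivial representation on $\bC y$.

\emph{Step 2: a harmonic cocycle.}
Put $b_n(g)=D_n^{-1/2}(\rho_n(g)y_n-y_n)$. For each $g$ this sequence is bounded, and $b=(b_n)_n$ is a cocycle into $\rho$. The operator
\[
\Delta_n=\sum_{s\in S}(1-\rho_n(s))^*(1-\rho_n(s))=2\sum_{s\in S}(1-\rho_n(s))
\]
satisfies $D_n\leq\Delta_n\leq4|S|$ and $\ip{(\Delta_n-D_n)y_n,y_n}\leq D_n^2$. Thus $\|(\Delta_n-D_n)y_n\|_2^2\leq4|S|D_n^2$, and so $\|\Delta_ny_n\|_2\lesssim D_n$. It follows that $\|\sum_sb_n(s)\|_2\lesssim D_n^{1/2}$. Hence $b$ is harmonic, and so is its component $b_0$ in $\cH_0$.

\emph{Step 3: the cocycle $b_0$ is nonzero.}
The map $g\mapsto\ip{b(g),y}$ is a homomorphism to $\bC$. Its real part is
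\[
-\lim_{n\to\omega}\tfrac12D_n^{1/2}\|b_n(g)\|_2^2=0,
\]
so it equals $i\varphi$ for a homomorphism $\varphi\colon\Gamma\to\bR$. Suppose that $b_0=0$. Then $\|b_n(s)-i\varphi(s)y_n\|_2\to0$ along $\omega$, and hence
\[
\big\|\rho_n(s)y_n-e^{iD_n^{1/2}\varphi(s)}y_n\big\|_2=o(D_n^{1/2})\qquad(s\in S)
\]
along $\omega$. For the vector $y_n$ and the character $\chi_n\,e^{iD_n^{1/2}\varphi}$, the sum defining $D_n$ is then $o(D_n)$ along $\omega$. This is impossible, since $D_n$ is the infimum of these sums and is positive.
\end{proof}

\subsection{Groups with rapid decay}

\begin{proof}[Proof of Theorem \ref{thmC}]
The representation $\ad$ is weakly contained in $\lambda$, so $\Gamma$ is not inner amenable. By Proposition \ref{prop:gauss}, $L(\Gamma)$ has a deformation of class $p$. Theorem \ref{thm:general} and Lemma \ref{lem:Np}(ii) give a nonzero harmonic cocycle into a representation $\rho$ with $\|\rho(k)\|\lesssim(1+R)^\alpha\|k\|_{p'}$ for $k$ supported in $\{|g|\leq R\}$. The stated inequality is the dual form of this one.
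\end{proof}

\section{Lattices in real and complex hyperbolic spaces}\label{sec:lattices}

Throughout this section, $Q=Q(X)\geq3$ and $\Gamma<G_X$ is a lattice, with $o$ and $\cD$ as in Section \ref{sec:prelim}. We write $B_R=B(o,R)$. For $x\in X$ and $R\geq0$, put
\[
A_R(x)=\{\gamma\in\Gamma:\gamma x\in B_R\}.
\]
By \eqref{eq:count}, $|A_R(x)|\lesssim e^{QR}$ uniformly in $x$.

\subsection{Rapid decay for balls}

For trivial $C$ and $s=Q/2$, the next lemma is the rapid decay inequality for geometric balls. The general case is a variant of the estimates of Sullivan and Corlette for the bottom of the spectrum \cite{Sul,Cor}.

\begin{lem}\label{lem:balls}
Let $s\geq Q/2$, and let $C\leq\Gamma$ be a subgroup with $\sum_{c\in C}e^{-sd(o,co)}<\infty$. Then
\[
\|\lambda_{\Gamma/C}(1_{A_R(x)})\|\lesssim(1+R)\,e^{sR}\,e^{Qd(o,x)/2},
\]
with a constant independent of $C$, $R$ and $x$.
\end{lem}

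\begin{proof}
We first show that for all $y,z\in X$,
\begin{equation}\label{eq:super}
\int_{B(z,R)}e^{-sd(z',y)}\,dz'\lesssim(1+R)\,e^{sR}\,e^{-sd(z,y)}.
\end{equation}
We have $d(z',y)=d(z,y)+d(z,z')-2(z'|y)_z$, where $(\cdot|\cdot)_z$ is the Gromov product. For integers $0\leq l\leq r$, consider the set of $z'$ with $r\leq d(z,z')<r+1$ and $l\leq(z'|y)_z<l+1$. By thinness of triangles, it lies within distance $r-l+O(1)$ of the point of $[z,y]$ at distance $l$ from $z$. Its volume is therefore $\lesssim e^{Q(r-l)}$, and its contribution to the integral is
\[
\lesssim e^{-sd(z,y)}e^{(Q-s)r+(2s-Q)l}\leq e^{-sd(z,y)}e^{sr}.
\]
Summing over $l\leq r\leq R$ gives \eqref{eq:super}.

The function $w(z)=\sum_{c\in C}e^{-sd(z,co)}$ is finite and $C$-invariant, and it varies by a factor at most $e^s$ over distance $1$. Put $m(x)=\#\{\gamma:d(\gamma x,x)\leq2\}$. Any such $\gamma$ satisfies $d(\gamma o,x)\leq d(o,x)+2$, so $m(x)\lesssim e^{Qd(o,x)}$ by \eqref{eq:count}. The unit balls centered at the points $\gamma x$, $\gamma\in\Gamma$, cover each point of $X$ at most $m(x)$ times. Hence, by \eqref{eq:super},
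\begin{equation}\label{eq:orbit}
\sum_{\gamma:\,\gamma x\in B(z,R)}w(\gamma x)\lesssim m(x)\int_{B(z,R+1)}w\lesssim m(x)(1+R)e^{sR}w(z).
\end{equation}

Define positive functions on $\Gamma/C$ by $f(gC)=w(g^{-1}x)$ and $f'(gC)=w(g^{-1}o)$. Applying \eqref{eq:orbit} to the orbit of $x$, and then to the orbit of $o$, we obtain
\begin{align*}
\sum_{\gamma\in A_R(x)}f(\gamma^{-1}gC)&\lesssim m(x)(1+R)e^{sR}f'(gC),\\
\sum_{\gamma\in A_R(x)}f'(\gamma gC)&\lesssim(1+R)e^{sR}f(gC).
\end{align*}
The Schur test completes the proof.
\end{proof}

\begin{prop}\label{prop:Nballs}
Let $2\leq p<Q$ and $1<a<\min(3/2,Q/p)$. Then
\[
N_p(1_{A_R(x)})\lesssim e^{(Q-a)R}\,e^{Qd(o,x)/2}\qquad(x\in X,\ R\geq0).
\]
Moreover, $\Gamma$ is not inner amenable.
\end{prop}

\begin{proof}
Write $k=1_{A_R(x)}$ and $t=d(o,x)$. Lemma \ref{lem:balls}, with $C$ trivial, gives $\|\lambda(k)\|\lesssim(1+R)e^{QR/2}e^{Qt/2}$. By \eqref{eq:RT},
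\[
\|k\|_{[p]}\lesssim(1+R)\,e^{(Q-Q/p)R}\,e^{Qt/2}.
\]

Let $C$ be the centralizer of an element $g\neq e$. If $g$ has infinite order, then $C$ preserves a set of one or two points of $\partial X$. So $C$ is amenable, and $\|\lambda_{\Gamma/C}(k)\|\leq\|\lambda(k)\|$.

If $g$ has finite order, then $C$ acts properly on the nonempty totally geodesic subspace $Y$ fixed by $g$. In the real case $g$ preserves orientation, so $Y$ has codimension at least $2$. In the complex case $Y$ is a proper complex subspace. In both cases the volume growth exponent of $Y$ is at most $Q-2$, and hence $\delta(C)\leq Q-2$. So Lemma \ref{lem:balls} applies with $s=Q-3/2$, which is at least $Q/2$.

Combining the two cases, we get $\|\ad(k)\|\lesssim(1+R)e^{(Q-3/2)R}e^{Qt/2}$. This proves the estimate. If $\ad$ had almost invariant vectors, we would have $|A_R(o)|=\|\ad(1_{A_R(o)})\|\lesssim e^{(Q-a)R}$, contradicting $\delta(\Gamma)=Q$.
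\end{proof}

\subsection{Vanishing of cohomology}

The next lemma is an $L^1$ version of Pansu's argument for the vanishing of $L^p$-cohomology \cite{Pan}.

\begin{lem}\label{lem:pansu}
Let $1<a<Q$ and $L>0$. Let $F$ be a smooth function on $X$ with $|F|\leq L$ on $B_1$ and $\int_{B_R}|\nabla F|\leq Le^{(Q-a)R}$ for all $R\geq1$. Then there is $c\in\bC$ such that $\int_{B_R}|F-c|\lesssim Le^{(Q-a)R}$ for all $R\geq1$.
\end{lem}

\begin{proof}
We may assume that $L=1$. Let $\Sigma$ be the unit sphere of $T_oX$, and put $F_r(\zeta)=F(\exp_o(r\zeta))$. For $r\geq1$ the volume density in polar coordinates is $\asymp e^{Qr}$, so
\begin{equation}\label{eq:shell}
\int_r^{r+1}\int_\Sigma|\nabla F|(\exp_o(r'\zeta))\,d\zeta\,dr'\lesssim e^{-ar}.
\end{equation}
Integrating along rays, we see that $F_r$ converges in $L^1(\Sigma)$ to a function $F_\infty$, with $\|F_r-F_\infty\|_1\lesssim e^{-ar}$ for $r\geq1$.

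Call a smooth vector field $V$ on $\Sigma$ horizontal if $X$ is real, or if $X$ is complex and $V(\zeta)\perp i\zeta$ for all $\zeta$. The map $\zeta\mapsto\exp_o(r\zeta)$ stretches horizontal vectors by the factor $\sinh r$. By \eqref{eq:shell},
\[
\int_r^{r+1}\|VF_{r'}\|_1\,dr'\lesssim\|V\|_\infty\,e^{(1-a)r}\longrightarrow0.
\]
Thus $VF_\infty=0$ in the sense of distributions. Horizontal fields and their brackets span every tangent space of the connected manifold $\Sigma$, so $F_\infty$ is a constant $c$. We have $|c|\lesssim\|F_1\|_1+1\lesssim1$. Integrating $\|F_r-c\|_1\lesssim e^{-ar}$ against $e^{Qr}\,dr$ gives the result.
\end{proof}

We deduce a version of Shalom's vanishing theorem \cite{Sha1} whose hypothesis is a norm inequality. This is the form we need, since the representation in Theorem \ref{thm:general} need not be an $\ell^p$-representation.

\begin{prop}\label{prop:vanish}
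Let $2\leq p<Q$, and let $\rho$ be a unitary representation of $\Gamma$ with $\|\rho(k)\|\lesssim N_p(k)$ for all $k\in\bC[\Gamma]$. Then every cocycle $b$ into $\rho$ is a coboundary.
\end{prop}

\begin{proof}
Fix $a$ as in Proposition \ref{prop:Nballs}. Applying the hypothesis to functions of modulus $1$ on $A_R(x)$, we get
\begin{equation}\label{eq:sum}
\sum_{\gamma\in A_R(x)}|\ip{\rho(\gamma)\xi,v}|\lesssim e^{(Q-a)R}e^{Qd(o,x)/2}\|\xi\|\,\|v\|
\end{equation}
for all vectors $\xi$ and $v$.

Define $\tilde b$ almost everywhere on $X$ by $\tilde b(z)=b(\gamma)$ for $z\in\gamma\cD$. It takes finitely many values on each ball, it vanishes on $\cD$, and $\tilde b(gz)=b(g)+\rho(g)\tilde b(z)$. If $z\in\gamma\cD$, then $d(z,\gamma o)\leq d(z,o)$, and so $d(o,\gamma o)\leq2d(o,z)$. Since $\|b(\gamma)\|\lesssim|\gamma|$, Lemma \ref{lem:cusps}(ii) gives
\begin{equation}\label{eq:growth}
\|\tilde b(z)\|\lesssim(1+d(o,z))\,e^{d(o,z)}.
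\end{equation}

Fix a unit vector $v$; the constants below do not depend on it. Put $f=\ip{\tilde b(\cdot),v}$ and
\[
\osc(z)=\int_{B(z,1)}|f(z')-f(z)|\,dz'.
\]
For $x\in\cD$ and $\gamma\in\Gamma$ we have $\osc(\gamma x)=\int_{B(x,1)}|\ip{\rho(\gamma)\tilde b(x'),v}|\,dx'$. Therefore, by \eqref{eq:sum} and \eqref{eq:growth},
\begin{align*}
\int_{B_R}\osc&=\int_\cD\int_{B(x,1)}\sum_{\gamma\in A_R(x)}|\ip{\rho(\gamma)\tilde b(x'),v}|\,dx'\,dx\\
&\lesssim e^{(Q-a)R}\int_\cD(1+d(o,x))\,e^{(1+Q/2)d(o,x)}\,dx\ \lesssim\ e^{(Q-a)R}.
\end{align*}
The last integral is finite by Lemma \ref{lem:cusps}(i), because $1+Q/2<Q$.

Let $F$ be the convolution of $f$ with a fixed smooth radial kernel of integral $1$, supported in the unit ball. Then $|F-f|+|\nabla F|\lesssim\osc$ almost everywhere, and $|F|\lesssim1$ on $B_1$. By Lemma \ref{lem:pansu}, there is $c_v\in\bC$ such that
\begin{equation}\label{eq:const}
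\int_{B_R}|\ip{\tilde b(z),v}-c_v|\,dz\lesssim e^{(Q-a)R}\qquad(R\geq1).
\end{equation}

For $g\in\Gamma$, let $m_R(g)$ be the average of $\tilde b$ over $B(go,R)$, so that $m_R(g)=b(g)+\rho(g)m_R(e)$. Since $B(go,R)\subseteq B_{R+d(o,go)}$, inequality \eqref{eq:const} gives $|\ip{m_R(g),v}-c_v|\leq K_ge^{-aR}$, with $K_g$ independent of $R$ and $v$. Taking the supremum over unit vectors $v$, we obtain
\[
\|m_R(g)-m_{R'}(e)\|\leq K_ge^{-aR}+K_ee^{-aR'}.
\]
So for all $g$, the vectors $m_R(g)$ converge to one and the same vector $\xi$ as $R\to\infty$. It follows that $\xi=b(g)+\rho(g)\xi$ for all $g$.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{thm}\label{thm:exponent}
Let $\Gamma<G_X$ be a lattice, with $Q=Q(X)\geq3$. Then $L(\Gamma)$ has a deformation of class $p$ for every $p>Q$, and none for $2\leq p<Q$.
\end{thm}

\begin{proof}
The first assertion follows from Propositions \ref{prop:cocycle} and \ref{prop:gauss}. Suppose that there is a deformation of class $p<Q$. By Proposition \ref{prop:Nballs}, $\Gamma$ is not inner amenable, so Theorem \ref{thm:general} gives a nonzero harmonic cocycle into a representation $\rho$ with $\|\rho(k)\|\leq\sqrt2\,N_p(k)$. By Proposition \ref{prop:vanish} this cocycle is a coboundary. But a harmonic coboundary is zero.
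\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Suppose that $\delta(\Lambda)<Q(X)$, and choose $p$ with $\max(2,\delta(\Lambda))<p<Q(X)$. By Propositions \ref{prop:cocycle} and \ref{prop:gauss}, every amplification of $L(\Lambda)$ has a deformation of class $p$. By Theorem \ref{thm:exponent}, $L(\Gamma)$ has none.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Write $G=G_X$ and $G'=G_{X'}$. In all three cases $\max(Q(X),Q(X'))\geq3$. Stable isomorphism is symmetric, so we may apply Theorem \ref{thmB} with the lattice of larger exponent in the role of $\Gamma$. It gives $Q(X)=Q(X')$, which is the assertion.
\end{proof}

\begin{cor}\label{cor:manifolds}
Let $V$ and $V'$ be complete orientable real hyperbolic manifolds of finite volume and of dimension at least $2$. If $L(\pi_1V)\cong L(\pi_1V')$, or if $C^*_\lambda(\pi_1V)\cong C^*_\lambda(\pi_1V')$, then $\dim V=\dim V'$.
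\end{cor}

\begin{proof}
The reduced $C^*$-algebras have a unique tracial state \cite{BCH}, so an isomorphism between them extends to the von Neumann algebras. By Theorem \ref{thmA}(i), it remains to exclude $\dim V=2$ and $\dim V'=3$, and this case is known. The group $\pi_1V'$ is finitely presented, sofic and torsion-free, and its first $\ell^2$-Betti number vanishes. So its factor is strongly $1$-bounded \cite{Shl}, and every finite generating tuple has free entropy dimension at most $1$ \cite{Jung}. The group $\pi_1V$ is a nonabelian free group or a closed surface group of genus at least $2$, and its factor has a generating tuple of free entropy dimension greater than $1$ \cite{Voi,BDJ}.
\end{proof}

Closed orientable hyperbolic manifolds exist in every dimension $n\geq2$ \cite{Bor}. Choosing one for each $n\geq3$ gives the infinite family of hyperbolic groups mentioned in the introduction.

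\begin{rem}
Our invariant takes the same value on lattices in $\SO_0(2m+1,1)$ and in $\PU(m,1)$, and we do not know whether their factors can be isomorphic. The argument also does not address embeddings. In Lemma \ref{lem:sigma} it is essential that the unitaries $u_g$ generate all of $M$.
\end{rem}

\end{document}
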